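\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, enumerate}

\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\SU}{\operatorname{SU}}

\def\K{\mathbb{K}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\calO{\mathcal{O}}
\def\calP{\mathcal{P}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Not}[Def]{Notation}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemme}[theo]{Lemma}

\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\title{The theta divisors of rank three vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On an arbitrary smooth projective curve, we compute the number of sections of a general twist of any vector bundle of rank at most $3$.
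In particular, every semistable bundle of rank $3$ and integral slope has a theta divisor, as conjectured by Beauville.
We view a bundle without a theta divisor as a family of singular matrices over the Jacobian.
The kernel and cokernel of this family then split a multiple of the principal polarization into two ample classes,
and in rank $3$ one of them must be principal.
The method also handles rank $4$ on smooth plane quartics. This answers two further questions of Beauville
on the least rank of a bundle without a theta divisor.
\end{abstract}

\section{Introduction}

Throughout, $X$ is a smooth connected projective curve of genus $g\geq 2$ over an algebraically closed field $\K$,
with canonical bundle $\omega$ and Jacobian $J=\Pic^0(X)$.
The \emph{class} of a line bundle on $J$ is its image in the N\'eron--Severi group, and $\theta$ is the class of a theta divisor.
We write $p$ and $\pi$ for the projections of $X\times J$ onto $X$ and $J$, and we omit $p^*$ and $\pi^*$ in tensor products.
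We fix $x_0\in X$, let $\calP$ be the Poincar\'e bundle on $X\times J$ which is trivial on $\{x_0\}\times J$,
and let $\calP_x\in \hat J:=\Pic^0(J)$ be its restriction to $\{x\}\times J$.

\noindent For a vector bundle $E$ on $X$, we set $E^\dagger:=E^*\otimes\omega$ and
$$h(E):=\min_{L\in J}\,h^0(E\otimes L), \qquad m(E):=\max_{S\subset E}\,\chi(S),$$
where $S$ ranges over the subbundles of $E$, including $0$ and $E$.
The minimum is attained for a general $L$, and obviously $h(E)\geq m(E)\geq 0$.
We call $E$ \textbf{regular} when $h(E)=m(E)$.

\noindent If $E$ is semistable, then $m(E)=\max(0,\chi(E))$, and regularity is the condition $(\ast)$ of Raynaud \cite{Raynaud}.
If moreover $E$ has slope $g-1$, regularity means that $\{L\in J\mid H^0(E\otimes L)\neq 0\}$ is a divisor rather than the whole of $J$.
One then says that $E$, or any twist of $E$ by a line bundle, \emph{has a theta divisor}.
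Following \cite{BeauvilleSurvey}, we let $r(X)$ be the least rank of a semistable bundle of integral slope which has none.

\vskip 2mm
\noindent The basic positive results are due to Raynaud \cite{Raynaud} and, in genus $3$, to Beauville \cite{Beauville23}:

\begin{theo}\label{known}
Assume $\K=\C$. Then $r(X)\geq 3$. If $g\leq 3$ or if $X$ is general, then $r(X)\geq 4$.
\end{theo}

\noindent Raynaud also gave the first bundles without a theta divisor. Examples of small rank were found by Pauly \cite{Pauly}:

\begin{theo}\label{PaulyTheo}
Assume $\K=\C$. Then $r(X)\leq g+2$. If $X$ is hyperelliptic, then $r(X)\leq 4$.
\end{theo}

\noindent In rank $3$, the general curve was treated by degeneration, and genus $3$ by a classification of families of
pairwise incident planes. Neither argument reaches the special curves of higher genus.
Beauville conjectured that rank $3$ bundles always have a theta divisor \cite[Conjecture 6.2]{BeauvilleSurvey}.
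He also asked whether $r(X)$ depends only on $g$, and whether its minimum over the curves of genus $g$ increases with $g$
\cite[Questions 6.4]{BeauvilleSurvey}. Our purpose is to prove the conjecture and to answer both questions.

\noindent The reader should know that the preprint \cite{Hitching} announces counter-examples to the conjecture
on all bielliptic curves of genus at least $5$. Our theorem contradicts that announcement.
We have not examined the construction in detail, and we do not claim to locate its faulty step.
Remark \ref{bielliptic} indicates why the additional endomorphism of a bielliptic Jacobian does not affect our proof.

\vskip 2mm
\noindent The method has an analogue for spaces of matrices of bounded rank. De Seguins Pazzis' proof \cite{dSP} of the theorem of
Flanders \cite{Flanders} rests on the following fact: if a matrix has the same rank as its invertible upper-left block $P$,
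then its lower-right block is determined by the other three, so that
\begin{equation}\label{block}
\begin{bmatrix} P & U\\ V & W\end{bmatrix}
=\begin{bmatrix} I \\ VP^{-1}\end{bmatrix}\,P\,\begin{bmatrix} I & P^{-1}U\end{bmatrix}.
\end{equation}
It is deduced in \cite{dSP} that the row part and the column part of a family of such matrices share a limited amount of room,
and that one of them collapses in the extremal case. A similar pattern appears for the family of matrices, parametrized by $J$, which computes
the cohomology of the bundles $E\otimes L$. In \cite{dSP} the room is the dimension of a totally singular subspace.
Here it is a first Chern class, as in the work of Eisenbud and Harris \cite{EH} on linear spaces of matrices of low rank.

\begin{Def}
Let $M$ be a line bundle on $J$. A \textbf{moving section} of $E$ with coefficient $M$ is a non-zero element of
$H^0(X\times J,E\otimes\calP\otimes M)$.
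\end{Def}

\begin{theo}\label{split}
Let $E$ be a vector bundle of rank $r$ with $h(E)>0$ and $h(E^\dagger)>0$.
Then $E$ and $E^\dagger$ have moving sections whose respective coefficients $M$ and $M'$ are ample,
and such that $M\otimes M'$ has class $r\theta$.
\end{theo}

\noindent In Section \ref{rank3}, we derive the conjecture from Theorem \ref{split}, using an argument of Kronecker's type on algebraic integers
and the irreducibility of the theta divisor of $J$. Theorem \ref{split} is proved in Section \ref{splitsection}.
The last section deals with rank $4$ in genus $3$. It uses Fourier--Mukai transforms of line bundles,
which Raynaud introduced in this subject to build his examples.

\noindent Here is our main theorem:

\begin{theo}\label{main}
${}$
\begin{enumerate}[(a)]
\item On every curve $X$, in every characteristic, all vector bundles of rank at most $3$ are regular.
In particular, every semistable bundle of rank $3$ and integral slope has a theta divisor.
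\item If $\K=\C$ and $X$ is non-hyperelliptic of genus $3$, then all vector bundles of rank $4$ on $X$ are regular.
\item Assume $\K=\C$. For every $g\geq 2$, the minimum of $r(X)$ over the curves of genus $g$ is $4$.
In genus $3$, one has $r(X)=4$ if $X$ is hyperelliptic, and $r(X)=5$ otherwise.
\end{enumerate}
\end{theo}

\section{The case of rank at most $3$}\label{rank3}

For a line bundle $M$ on $J$, let $\phi_M:J\rightarrow \hat J$ be the homomorphism $a\mapsto t_a^*M\otimes M^{-1}$.
It depends only on the class of $M$, and does so additively. We will use the following classical facts, which hold in every characteristic
(see \cite[\S 6]{Milne} for the first one and \cite[\S\S 6, 8, 16, 20, 21]{Mumford} for the others).
\begin{enumerate}[(J1)]
\item The class $\theta$ is a principal polarization, and the theta divisor is irreducible.
The map $j:x\mapsto\calP_x$ is, up to sign, the Abel--Jacobi map followed by the isomorphism $\phi_\theta$.
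In particular, $j(X)$ generates $\hat J$.
\item Call $\alpha\in\End(J)$ \emph{symmetric} when it is fixed by the Rosati involution, i.e.\ $\phi_\theta\,\alpha=\hat\alpha\,\phi_\theta$.
Its minimal polynomial is then monic with integer coefficients, and has simple real roots, which we call the \emph{eigenvalues} of $\alpha$.
All the elements of $\Z[\alpha]$ are symmetric.
\item The endomorphism $\alpha_M:=\phi_\theta^{-1}\phi_M$ is symmetric.
If $M$ is ample, then the eigenvalues of $\alpha_M$ are positive and $h^0(M)^2=\deg\alpha_M$.
\item Let $M$ be a line bundle with a non-zero section on an abelian variety.
If $\Ker\phi_M$ is finite, then $M$ is ample. If $\phi_M=0$, then $M$ is trivial.
\end{enumerate}

\noindent We first describe a minimal counter-example.

\begin{lemme}\label{minimal}
Let $E$ be a non-regular bundle on $X$ of the least possible rank. Then $E^\dagger$ is not regular either.
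Moreover $h(E)>0$, and $h(S)=0$ for every subbundle $S\neq E$ of $E$.
\end{lemme}

\begin{proof}
Serre duality gives $h(E^\dagger)=h(E)-\chi(E)$. The subbundles of $E^\dagger$ are the bundles $(E/S)^\dagger$, and
$\chi\bigl((E/S)^\dagger\bigr)=\chi(S)-\chi(E)$. Hence $m(E^\dagger)=m(E)-\chi(E)$, and $E^\dagger$ is not regular.
Also $h(E)>m(E)\geq 0$.

Assume $h(S)>0$ for some subbundle $S\neq E$. As $S$ is regular, it has a subbundle $S_1\neq 0$ with $\chi(S_1)=h(S)$.
From $\chi(S_1)\leq h(S_1)\leq h(S)$, we get $H^1(S_1\otimes L)=0$ for a general $L\in J$, hence $h(E)=\chi(S_1)+h(E/S_1)$.
As $E/S_1$ is regular, $h(E/S_1)=\chi(S_2/S_1)$ for some subbundle $S_2$ of $E$ containing $S_1$.
Then $h(E)=\chi(S_2)$, a contradiction.
\end{proof}

\begin{Not}
Let $s$ be a moving section of $E$ with coefficient $M$. We denote by
$$s_x\in E_x\otimes H^0(J,M\otimes\calP_x) \qquad\text{and}\qquad s^L\in H^0(X,E\otimes L)$$
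its restrictions to $\{x\}\times J$ and $X\times\{L\}$, the latter being defined up to a non-zero scalar.
They are non-zero for a general $x$ and a general $L$.
\end{Not}

\begin{lemme}\label{principal}
Assume $E$ has a moving section $s$ with an ample coefficient $M$ such that $\alpha_M$ is an automorphism.
Then $E$ has a line subbundle $S$ with $h(S)>0$.
\end{lemme}

\begin{proof}
By (J3), $H^0(J,M\otimes\calP_x)$ has dimension $1$ for every $x\in X$. Thus $s_x=e_x\otimes\sigma_x$ for some $e_x\in E_x$
and some section $\sigma_x$, and so $s^L(x)\in e_x\otimes L_x$ for every $L\in J$.
Choose $L_0$ with $s^{L_0}\neq 0$, and let $S$ be the line subbundle of $E$ such that $s^{L_0}$ is a section of $S\otimes L_0$.
Then $S_x=\K\,e_x$ for all but finitely many $x$. Therefore every $s^L$ is a section of $S\otimes L$, and $h(S)>0$.
\end{proof}

\begin{proof}[Proof of statement (a) in Theorem \ref{main}]
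Line bundles are regular, since a general line bundle of degree $d$ has $\max(0,d-g+1)$ independent sections.
Assume that a non-regular bundle $E$ of the least possible rank has rank $r\in\{2,3\}$.
Lemma \ref{minimal} applies to both $E$ and $E^\dagger$, so Theorem \ref{split} provides moving sections with ample coefficients $M$ and $M'$
such that $\alpha_M+\alpha_{M'}=r$. By Lemmas \ref{minimal} and \ref{principal}, neither $\alpha_M$ nor $\alpha_{M'}$ is an automorphism.
In view of (J3), this contradicts point (ii) of the next lemma.
\end{proof}

\begin{lemme}\label{arith}
${}$
\begin{enumerate}[(i)]
\item The only symmetric idempotents of $\End(J)$ are $0$ and $1$.
\item Let $\alpha$ and $\alpha'$ be symmetric endomorphisms of $J$ with positive eigenvalues, whose sum is an integer $r\leq 3$.
Then $\alpha$ or $\alpha'$ is an automorphism.
\end{enumerate}
\end{lemme}

\begin{proof}
Point (i) is the classical indecomposability of Jacobians, and we recall the argument.
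Let $e$ be a symmetric idempotent, so that $J=J_1\times J_2$ with $J_1:=\im e$ and $J_2:=\im(1-e)$.
Since $(1-\hat e)\,\phi_\theta\,e=0$, the bundle $\phi_\theta(a)$ is trivial on $J_2$ for every $a\in J_1$.
By the seesaw principle, the line bundle of a theta divisor $\Theta$ is then an exterior product $M_1\boxtimes M_2$ of ample bundles.
The K\"unneth formula gives $\Theta=\Theta_1\times J_2+J_1\times\Theta_2$ with $\Theta_i\in|M_i|$.
As $\Theta$ is irreducible, $J_1=0$ or $J_2=0$.

\vskip 2mm
\noindent For (ii), set $\gamma:=\alpha\alpha'=\alpha(r-\alpha)$. The eigenvalues of $\alpha$ lie in $(0,r)$,
so those of $\gamma$ lie in $(0,r^2/4]\subset(0,9/4]$. For $c$ in the latter interval,
$$c(c-2)=(c-1)^2-1\in[-1,9/16],$$
hence $|c(c-2)|\leq 1$, with equality only if $c=1$.
Let $c\neq 2$ be an eigenvalue of $\gamma$. Its conjugates are also eigenvalues of $\gamma$.
Thus $c(c-2)$ is a non-zero algebraic integer whose conjugates all have absolute value at most $1$.
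Their product is a non-zero integer, so $|c(c-2)|=1$ and $c=1$.

By (J2), it follows that $(\gamma-1)(\gamma-2)=0$. Hence $\gamma-1$ is a symmetric idempotent, and (i) leaves two cases.
\begin{itemize}
\item If $\gamma=1$, then $\alpha$ is an automorphism.
\item If $\gamma=2$, then $r^2/4\geq 2$, so $r=3$ and $(\alpha-1)(\alpha-2)=0$.
Applying (i) to $\alpha-1$, we find $\alpha=1$ or $\alpha=2$. In the second case $\alpha'=1$. \qedhere
\end{itemize}
\end{proof}

\begin{Rem}\label{bielliptic}
Let $f$ be a double cover from $X$ to an elliptic curve. The symmetric endomorphism $\nu:=f^*\circ\operatorname{Nm}_f$ has eigenvalues $0$ and $2$.
It yields a splitting $2=\nu+(2-\nu)$, but neither term comes from an ample class.
More generally, for integers $k$ and $n\neq 0$, the eigenvalues $k$ and $k+2n$ of $k+n\nu$ cannot both lie in $(0,3)$.
This shows why the ampleness in Theorem \ref{split} matters.
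\end{Rem}

\noindent Statement (a) has the following consequence for the moduli space $\SU_X(r)$ of semistable bundles of rank $r$ with trivial determinant.

\begin{cor}\label{thetamap}
Assume $\K=\C$. For every curve $X$, the determinant line bundle on $\SU_X(3)$ is globally generated,
and the theta map $\SU_X(3)\rightarrow|3\Theta|$ is a finite morphism.
\end{cor}

\begin{proof}
By \cite{BNR}, the theta map, which sends a bundle to its theta divisor, is the rational map defined by the determinant line bundle,
and its base points are the bundles without a theta divisor (see also \cite[\S 1]{BeauvilleSurvey}).
By statement (a), there are none. The morphism is finite because the determinant line bundle is ample.
\end{proof}

\section{A splitting theorem for families of singular matrices}\label{splitsection}

We now prove Theorem \ref{split}. From Section \ref{rank3}, only the notation and the facts (J1) and (J4) will be used.
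Recall that a torsion-free coherent sheaf on a smooth variety is locally free outside a closed subset of codimension at least $2$.
Line bundles, and sections of vector bundles, extend uniquely across such a subset. In particular, such a sheaf has a determinant.

\noindent We begin with the global form of identity \eqref{block}.

\begin{lemme}\label{factor}
Let $u:A\rightarrow B$ be a morphism of vector bundles on a smooth irreducible variety.
Set $N:=\Ker u\subset A$ and $N':=\Ker u^t\subset B^*$. Then there is an effective divisor $T$, possibly zero, such that
$$\det B\otimes(\det A)^{-1}\simeq(\det N)^{-1}\otimes\calO(T)\otimes(\det N')^{-1}.$$
\end{lemme}

\begin{proof}
Let $\rho$ be the generic rank of $u$. The sheaves $A/N$ and $B^*/N'$ are torsion-free of rank $\rho$.
After removing a closed subset of codimension at least $2$, we may assume that they are locally free.
The image of $u$ is annihilated by $N'$, so $u$ factors as
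$$A\longrightarrow A/N\overset{v}{\longrightarrow}(B^*/N')^*\longrightarrow B.$$
In suitable bases at the generic point, this is the factorization \eqref{block}, with $v$ represented by the invertible block $P$ of size $\rho$.
Hence $\det v$ is a non-zero section of
$$\det(A/N)^{-1}\otimes\det(B^*/N')^{-1}\simeq(\det A)^{-1}\otimes\det N\otimes\det B\otimes\det N',$$
and we let $T$ be its divisor.
\end{proof}

\noindent The next two lemmas turn a kernel into a moving section with an ample coefficient.

\begin{lemme}\label{cramer}
Assume $h(E)>0$, and set $N_E:=\pi_*(E\otimes\calP)$.
Then $E$ has a moving section whose coefficient has the same class as $(\det N_E)^{-1}$.
\end{lemme}

\begin{proof}
The sheaf $N_E$ is torsion-free of rank $h:=h(E)$. Let $J^\circ$ be the open set on which it is locally free.
Its generic fibre $H$ is the space of sections of $E\otimes\calP$ on the curve $X_{\K(J)}$.
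For $x\in X(\K)$ and $\ell\in E_x^*$, evaluating at $x$ and applying $\ell$ gives a morphism $N_E\rightarrow\calP_x$,
hence a linear form on $H$ up to a scalar. These forms span $H^*$, because a non-zero section has only finitely many zeros.
Choose $h-1$ independent ones, attached to points $x_1,\dots,x_{h-1}$. Contraction with them is a non-zero morphism
$$\det N_E\longrightarrow N_E\otimes\calP_{x_1}\otimes\cdots\otimes\calP_{x_{h-1}}$$
over $J^\circ$. With $M:=(\det N_E)^{-1}\otimes\calP_{x_1}\otimes\cdots\otimes\calP_{x_{h-1}}$,
this is a non-zero section of $E\otimes\calP\otimes M$ on $X\times J^\circ$. It extends to $X\times J$.
\end{proof}

\begin{lemme}\label{ample}
The coefficient $M$ of any moving section $s$ is ample.
\end{lemme}

\begin{proof}
Let $Y$ be the identity component of $\Ker\phi_M$, with its reduced structure. It is an abelian subvariety of $J$.
Let $x$ and $y$ be points of $X$ with $s_x\neq 0$ and $s_y\neq 0$. Then $M\otimes\calP_x$ and $M\otimes\calP_y$ have non-zero sections,
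and we choose a point $a\in J$ at which neither of these sections vanishes. The line bundles
$$(t_a^*M\otimes\calP_x)_{|Y}\qquad\text{and}\qquad(t_a^*M\otimes\calP_y)_{|Y}$$
have non-zero sections and are invariant under the translations of $Y$. By (J4), both are trivial,
so $\calP_x$ and $\calP_y$ have isomorphic restrictions to $Y$.

The morphism $x\mapsto(\calP_x)_{|Y}$ from $X$ to $\hat Y$ is thus constant on a dense open set, hence constant, and it vanishes at $x_0$.
By (J1), the restriction map $\hat J\rightarrow\hat Y$ is zero. It is also onto, so $Y=0$.
Now (J4) shows that $M\otimes\calP_x$ is ample, and therefore so is $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Choose an effective divisor $\Delta$ on $X$ such that $H^1(E(\Delta)\otimes L)=0$ for every $L\in J$.
Restriction to $\Delta$ is a morphism of vector bundles
$$u:\;A:=\pi_*\bigl(E(\Delta)\otimes\calP\bigr)\longrightarrow B:=\pi_*\bigl(E(\Delta)_{|\Delta}\otimes\calP\bigr)$$
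which represents $R\pi_*(E\otimes\calP)$. Thus $\Ker u=N_E$, and relative Serre duality gives
$$\Ker u^t=\bigl(R^1\pi_*(E\otimes\calP)\bigr)^*\simeq\pi_*(E^\dagger\otimes\calP^{-1})\simeq(-1)^*N_{E^\dagger}.$$
Since $(-1)^*$ preserves classes, the determinants of $\Ker u^t$ and $N_{E^\dagger}$ have the same class.

For a coherent sheaf $F$ on $X$, set $\lambda(F):=\bigl(\det R\pi_*(F\otimes\calP)\bigr)^{-1}$, so that $\lambda(E)=\det B\otimes(\det A)^{-1}$.
It is well known that $\lambda(E)$ has class $r\theta$. Indeed, $\lambda$ is multiplicative in short exact sequences.
It takes the skyscraper sheaf at $x$ to $\calP_x^{-1}$, which has class $0$, and a line bundle of degree $g-1$
to the line bundle of the corresponding theta divisor. It therefore takes every line bundle to a bundle of class $\theta$,
and $E$ is a successive extension of $r$ line bundles.

By Lemma \ref{factor}, there is an effective divisor $T$ such that
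$$(\det N_E)^{-1}\otimes\calO(T)\otimes(\det N_{E^\dagger})^{-1}$$
has class $r\theta$. We apply Lemma \ref{cramer} to $E$ and to $E^\dagger$, and multiply the second moving section by an equation of $T$.
The product of the two resulting coefficients has class $r\theta$, and both are ample by Lemma \ref{ample}.
\end{proof}

\section{The case of rank $4$ in genus $3$}

In this section, $\K=\C$.

\subsection{A short review of Raynaud's bundles}

Let $M$ be an ample line bundle on $J$. On the tangent space of $J$ at $0$, the endomorphism $\alpha_M$ is self-adjoint
for the Hermitian form of $\theta$. Let $a_1,\dots,a_g$ be its eigenvalues there, counted with multiplicity.
They are the roots of its minimal polynomial, and $h^0(M)=a_1\cdots a_g$. We set
$$R_M:=\bigl(p_*(\calP\otimes M)\bigr)^*.$$
This is a vector bundle on $X$, whose fibre at $x$ is $H^0(J,M\otimes\calP_x)^*$.
A moving section of $E$ with coefficient $M$ is the same thing as a non-zero morphism $R_M\rightarrow E$.
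When $M$ has class $n\theta$, the bundle $R_M$ and the following computation are Raynaud's \cite{Raynaud}.

\begin{lemme}\label{slope}
The bundle $R_M$ is semistable, with rank $a_1\cdots a_g$ and slope $\sum_{i=1}^g a_i^{-1}$.
\end{lemme}

\begin{proof}
One has $R_M=j^*G$, where $G$ is the dual of the Fourier--Mukai transform of $M$.
By \cite[Proposition 3.11]{Mukai}, $\phi_M^*G$ is a direct sum of $h^0(M)$ copies of $M$.
Hence $R_M$ becomes a direct sum of copies of one line bundle on a finite \'etale cover of $X$, and so it is semistable.

The rational class $\xi:=\phi_\theta^*\,c_1(G)/\rk G$ satisfies $\alpha_M^*\,\xi=c_1(M)$.
Its associated endomorphism $\beta\in\End(J)\otimes\mathbb{Q}$ therefore satisfies $\alpha_M\,\beta\,\alpha_M=\alpha_M$,
i.e.\ $\beta=\alpha_M^{-1}$. By (J1) and Poincar\'e's formula, the slope of $R_M$ is $\xi\cdot\theta^{g-1}/(g-1)!$.
This number is the trace of $\beta$ on the tangent space (see \cite[\S\S 5.2 and 11.2]{BL}).
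\end{proof}

\noindent We also need the isogeny $\sigma:(a,b)\mapsto(a+b,a-b)$ of $J\times J$.
The kernel of its dual consists of the bundles $\eta\boxtimes\eta$ with $\eta\in\hat J[2]$, hence
\begin{equation}\label{push}
\sigma_*\calO_{J\times J}\simeq\bigoplus_{\eta\in\hat J[2]}\eta\boxtimes\eta.
\end{equation}
Let $\vartheta$ be Riemann's theta function and $\Lambda$ the line bundle of which it is a section.
Then $\sigma^*(\Lambda\boxtimes\Lambda)\simeq\Lambda^2\boxtimes\Lambda^2$, and the classical addition formula reads
\begin{equation}\label{addition}
\vartheta(a+b)\,\vartheta(a-b)=\sum_{k=1}^{2^g}\Theta_k(a)\,\Theta_k(b),
\end{equation}
where the second order theta functions $\Theta_k$ form a basis of $H^0(J,\Lambda^2)$.

\subsection{From rank $4$ bundles to theta functions of order $2$ \ldots}

Assume from now on that $g=3$ and that $E$ is a non-regular bundle of rank $4$ on $X$. We will prove that $X$ is hyperelliptic.

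\noindent By statement (a), Lemma \ref{minimal} applies to $E$ and $E^\dagger$.
Let $s$ and $s'$ be the moving sections given by Theorem \ref{split}, with coefficients $M$ and $M'$.
The associated morphisms
\begin{equation}\label{onto}
R_M\longrightarrow E\qquad\text{and}\qquad R_{M'}\longrightarrow E^\dagger
\end{equation}
are generically onto. Indeed, let $S$ be the subbundle generated by the image of the first one.
Every $s^L$ is a section of $S\otimes L$, so $h(S)>0$, and $S=E$ by Lemma \ref{minimal}. The same argument applies to the second one.

\begin{prop}\label{twotheta}
Both $M$ and $M'$ have class $2\theta$.
\end{prop}

\begin{proof}
Let $a_1,a_2,a_3$ be the eigenvalues of $\alpha:=\alpha_M$. Those of $\alpha_{M'}=4-\alpha$ are the numbers $4-a_i$,
so $c_i:=a_i(4-a_i)$ lies in $(0,4]$. Compare the ranks and the slopes in \eqref{onto}, using Lemma \ref{slope}.
Since the slopes of $E$ and $E^\dagger$ add up to $2g-2=4$, we obtain
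\begin{equation}\label{ineq}
\prod_{i=1}^3a_i\geq 4,\qquad\prod_{i=1}^3(4-a_i)\geq 4,\qquad
\sum_{i=1}^3\frac{1}{c_i}=\frac14\sum_{i=1}^3\Bigl(\frac{1}{a_i}+\frac{1}{4-a_i}\Bigr)\leq 1.
\end{equation}
Each $1/c_i$ is at least $1/4$, so the last inequality forces $c_i\in[2,4]$ for all $i$.
The algebraic integer $c_i-3$ then has all its conjugates in $[-1,1]$. Considering its norm, we find $c_i\in\{2,3,4\}$.

If $c_i=2$, then $a_i=2\pm\sqrt2$, and the conjugate of $a_i$ is another eigenvalue.
Two of the numbers $c_1,c_2,c_3$ are then equal to $2$, which contradicts \eqref{ineq}.
Hence $(a_i-2)^2=4-c_i\in\{0,1\}$ for all $i$. Thus $(\alpha-2)^2$ is a symmetric idempotent, and it equals $0$ or $1$ by Lemma \ref{arith}.
If it equals $1$, then every $a_i$ is $1$ or $3$. Two of them coincide, so one of the products in \eqref{ineq} is at most $3$, a contradiction.
Therefore every $a_i$ equals $2$, and $\alpha_M=\alpha_{M'}=2$.
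\end{proof}

\subsection{\ldots and back to the curve}

Let us pair $s$ with $s'$ through the natural map $E\otimes E^\dagger\rightarrow\omega$, and set
$$\tau(x,a,b):=\bigl\langle s(x,a),s'(x,b)\bigr\rangle\qquad\text{for }(x,a,b)\in X\times J\times J.$$
After trivializing $\omega_x$, the restriction of $\tau$ to $\{x\}\times J\times J$ is a tensor
$$\tau_x\in H^0(J,M\otimes\calP_x)\otimes H^0(J,M'\otimes\calP_x).$$
As a bilinear form, it is the pull-back under \eqref{onto} of the perfect pairing between $E_x$ and $E^\dagger_x$.
Hence \emph{$\tau_x$ has rank $4$ for a general $x$.}

\vskip 2mm
\noindent We now compute this rank in another way. The map $\sigma^*$ is onto on $\Pic^0(J\times J)$.
By Proposition \ref{twotheta}, there are thus line bundles $\Lambda_1$ and $\Lambda_2$ of class $\theta$ such that
$M\boxtimes M'\simeq\sigma^*(\Lambda_1\boxtimes\Lambda_2)$.
By the seesaw principle, the tensor product of the pull-backs of $\calP$ under the maps $(x,a,b)\mapsto(x,a)$ and $(x,a,b)\mapsto(x,b)$
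is its pull-back under $(x,a,b)\mapsto(x,a+b)$. So $\tau$ is a section of
$$(\operatorname{id}_X\times\sigma)^*\bigl((\omega\otimes\calP\otimes\Lambda_1)\boxtimes\Lambda_2\bigr).$$
By \eqref{push} and the K\"unneth formula, pulling back identifies the space of such sections with
\begin{equation}\label{sum}
\bigoplus_{\eta\in\hat J[2]}H^0(X,D_\eta)\otimes H^0(J,\Lambda_2\otimes\eta),
\qquad\text{where } D_\eta:=\omega\otimes p_*(\calP\otimes\Lambda_1\otimes\eta).
\end{equation}

\begin{lemme}\label{roots}
The $D_\eta$ are pairwise non-isomorphic line bundles of degree $1$ on $X$, and they all have the same square.
\end{lemme}

\begin{proof}
By Lemma \ref{slope}, $D_\eta$ is a line bundle of degree $(2g-2)-g=1$.
Write $\eta=\phi_\theta(\varepsilon)$ with $\varepsilon\in J[2]$, so that $\Lambda_1\otimes\eta\simeq t_\varepsilon^*\Lambda_1$.
Viewing $\varepsilon$ as a line bundle on $X$, we have $(\operatorname{id}_X\times t_\varepsilon)^*\calP\simeq\varepsilon\otimes\calP$, hence
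$$\varepsilon\otimes p_*(\calP\otimes\Lambda_1\otimes\eta)\simeq
p_*\,(\operatorname{id}_X\times t_\varepsilon)^*(\calP\otimes\Lambda_1)\simeq p_*(\calP\otimes\Lambda_1).$$
Thus $\varepsilon\otimes D_\eta$ does not depend on $\eta$, which proves the remaining two claims.
\end{proof}

\noindent Assume that $X$ is not hyperelliptic. If two of the $D_\eta$ had non-zero sections, then Lemma \ref{roots}
would give distinct points $y$ and $z$ with $2y\sim 2z$, hence a pencil of degree $2$ on $X$.
So at most one summand of \eqref{sum} is non-zero, and $\tau$ belongs to it.
For a general $x$, we therefore have $\tau_x=\sigma^*(\vartheta_1\boxtimes\vartheta_2)$,
where $\vartheta_1$ and $\vartheta_2$ are non-zero sections of line bundles of class $\theta$.
Up to scalars, these sections are translates of $\vartheta$.
Since $\sigma$ is onto, $\tau_x$ is then a multiple of a translate of $\sigma^*(\vartheta\boxtimes\vartheta)$ by a point of $J\times J$.
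Such a translation does not change the rank of the tensor, so \eqref{addition} shows that $\tau_x$ has rank $8$.
This is a contradiction, and statement (b) is proved.

\begin{Rem}
As in Corollary \ref{thetamap}, it follows that the theta map $\SU_X(4)\rightarrow|4\Theta|$ is a finite morphism for every smooth plane quartic $X$.
We do not know whether $r(X)=4$ characterizes hyperelliptic curves when $g\geq 4$.
\end{Rem}

\noindent Finally, statement (a) gives $r(X)\geq 4$ for every curve, and statement (b) gives $r(X)\geq 5$ for every non-hyperelliptic curve of genus $3$.
By Theorem \ref{PaulyTheo}, the first bound is attained by the hyperelliptic curves of every genus, and the second one is an equality.
This proves statement (c) and completes the proof of Theorem \ref{main}.

\end{document}
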